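\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\op}{\operatorname}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\End}{\op{End}}
\newcommand{\Nat}{\op{Nat}}
\newcommand{\NH}{\mathrm{NH}}
\newcommand{\id}{\op{id}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
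\newcommand{\cW}{\mathcal{W}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\step}[1]{\vskip.1in\noindent{\bf Step #1.}}

\begin{document}

\title[Khovanov homology in fibered $3$-manifolds]{Khovanov homology for arbitrary links in fibered $3$-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We (i) attach categories to bordered surfaces with marked points, and functors to all tangles in thickened surfaces, and (ii) take Hochschild homology to obtain a Khovanov homology over $\Z/2$ for all links, transverse or not, in a compact oriented fibered $3$-manifold with nonempty boundary. The invariant is finitely generated over the ring of symmetric functions in each weight and satisfies the unoriented skein exact triangle. It gives Khovanov homology for links in a ball and annular Khovanov homology for the solid torus. In the complement of a fibered knot in a homology sphere it is triply graded and finite-dimensional in each degree. This realizes algebraically a link homology proposed by Colin-Honda-Tian \cite{CHT}.
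\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Khovanov homology \cite{Kh} is defined from a projection of a link $\ell\subset S^3$, and its known extensions mostly concern $3$-manifolds in which links can still be projected. These include interval bundles over surfaces \cite{APS,QW}, their connected sums \cite{Du}, and connected sums of $S^1\times S^2$ \cite{Ro,Wi}. The skein lasagna modules of \cite{MWW} are defined in much greater generality, but they come with no general finiteness theorem.

Colin, Honda and Tian \cite{CHT} proposed to replace the projection by a fibration $M\to S^1$. Starting from the symplectic Khovanov homology of Seidel-Smith \cite{SS}, they assign a Fukaya category to the fiber $S$, marked at the points $\bx=S\cap\ell$. When $\ell$ is transverse to the fibers, the monodromy is a bimodule over this category, and its Hochschild homology is invariant under transverse isotopy. They conjecture that bimodules for cups and caps turn this into an invariant of arbitrary links \cite[Sections 1.1 and 5]{CHT}. Park \cite{Pa} has since asked for a Khovanov homology of links in the complement of a fibered knot $K$ which arises as such a trace and reduces to annular Khovanov homology when $K$ is the unknot.

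In this paper we construct a theory of this kind by algebraic means. There are two tasks: (1) to define surface categories and prove that they do not depend on a decomposition of the surface, and (2) to define cups and caps and prove invariance under all isotopies. Throughout, $\F=\Z/2$ and $\Lambda=\F[e_1,e_2,\dots]$ is the ring of symmetric functions.

Section~\ref{sec: modules} collects some general facts on modules over the nilHecke category. Tasks (1) and (2) occupy Parts 1 and 2, whose results are stated in Sections~\ref{ssec: intro1} and \ref{ssec: intro2}.

\subsection{Surface categories}\label{ssec: intro1}

A {\em bordered surface} is a compact connected oriented surface $S$ with nonempty boundary, together with a finite set $\tau\subset\partial S$ of {\em stops} which meets every boundary component. Diffeomorphisms preserve the orientation and the set of stops. Let $\bx\subset\op{int}S$ be a finite set of {\em marked points}.

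\begin{thm}\label{thm: surface}
There are $\Lambda$-linear differential categories $\cC(S,\bx)=\oplus_{k\geq0}\cC_k(S,\bx)$, with one action of the nilHecke category for each stop, such that:
\be
\item a diffeomorphism $h:(S,\bx)\to(S',\bx')$ induces an equivalence $h_*$, which depends up to isomorphism only on the isotopy class of $h$, and $(hh')_*\cong h_*h'_*$;
\item cutting $S$ along arcs expresses $\cC(S,\bx)$ as a relative tensor product of the categories of the pieces, compatibly with (1) and with further cutting.
\ee
\end{thm}

The disk with two stops is assigned the nilHecke algebras, which are Koszul dual to the local model $R_k^{\op{nil}}$ of \cite{CHT}. The general case is glued from polygons. The main point is that the polygon categories are {\em rigid}, so that the relations among changes of decomposition hold automatically.

\begin{rmk}
The gluing scheme follows the construction of topological Fukaya categories by Dyckerhoff-Kapranov \cite{DK} and Haiden-Katzarkov-Kontsevich \cite{HKK}. For the strands algebras of \cite{LOT}, gluing over a monoidal category is due to Manion-Rouquier \cite{MR}, and a geometric version was given by Shende-Zhou \cite{SZ}, who announce an extension to Coulomb branches. Our triangle plays the role of Rouquier's tensor product of $2$-representations; see also McMillan \cite{Mc}. When $S$ is an annulus, the relation between nilHecke diagrams and Floer theory is due to \cite{ADLSZ}. Different surface categories, built from Bar-Natan's cobordisms, appear in \cite{HRW}.
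\end{rmk}

\subsection{Khovanov homology of a link in a fibered $3$-manifold}\label{ssec: intro2}

Tangles and links are unoriented and unframed unless stated otherwise.

\begin{thm}\label{thm: tangle}
A tangle $T\subset \op{int}S\times[0,1]$ from $\bx$ to $\bx'$ induces a $\Lambda$-linear functor $\cC(T):\cC(S,\bx)\to\cC(S,\bx')$, which preserves $2k-|\bx|$ and commutes with the nilHecke actions. Up to isomorphism, $\cC(T)$ depends only on the isotopy class of $T$ and is compatible with composition and with diffeomorphisms of $S$. The functors of a crossing and of its two resolutions form an exact triangle.
\end{thm}

Let $\pi:M\to S^1$ be a fibration with fiber a bordered surface $S$ and monodromy $h$. The stops sweep out a $1$-manifold $\Gamma\subset\partial M$. Cutting a link $\ell\subset\op{int}M$ along a generic fiber gives a tangle $T$ from $\bx$ to $h^{-1}(\bx)$. For $w=2k-|\bx|$ we set
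\begin{equation}\label{eq: def}
Kh_w(M,\ell):=HH_*\big(\cC_k(S,\bx),\,h_*\circ\cC(T)\big),
\end{equation}
and we set $Kh_w(M,\ell)=0$ for all other $w\in\Z$. Write $Kh(M,\ell)=\oplus_wKh_w(M,\ell)$. Our main result is the following.

\begin{thm}\label{thm: link}
The $\Lambda$-module $Kh_w(M,\ell)$ depends only on $(M,\pi,\Gamma)$ and on the isotopy class of $\ell$ in $M$. Moreover:
\be
\item it is finitely generated;
\item the groups of a link and of its two resolutions at a crossing form an exact triangle;
\item if $\ell$ meets some fiber transversely in $n$ points, then $Kh_w(M,\ell)=0$ for $w<-n$, and if $\ell$ is transverse to all fibers, then $Kh_{-n}(M,\ell)=\F$.
\ee
\end{thm}

The next theorem justifies the name.

\begin{thm}\label{thm: comparison} $\mbox{}$
\be
\item If $\ell_0$ lies in a ball disjoint from $\ell$, then $Kh_w(M,\ell\sqcup\ell_0)\cong Kh_w(M,\ell)\otimes Kh(\ell_0;\F)$.
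\item If $M=D^2\times S^1$ and $|\tau|=1$, then $Kh_w(M,\ell)$ is isomorphic, as a vector space, to the annular Khovanov homology of $\ell$ in annular degree $w$.
\ee
\end{thm}

So far $w$ is the only grading. Two more are available in the situation considered by Park.

\begin{thm}\label{thm: grading}
Let $M$ be the exterior of a fibered knot in an integer homology sphere, let $\Gamma$ be a meridian, and let $\ell$ be oriented. Then $Kh(M,\ell)$ has a bigrading $(i,j)\in\Z^2$, which is an invariant of $\ell$ up to an overall shift. The element $e_r\in\Lambda$ has bidegree $(0,2r)$, and for each $w$ and $j$ the space $\oplus_iKh_w^{i,j}(M,\ell)$ is finite-dimensional.
\end{thm}

\begin{rmk}
For the disk, the use of a spherical object for the cup and of its twist for the crossing comes from \cite{KS,CK,We,AS}. Identifying functors through morphism spaces concentrated in degree zero is a method used by LePage-Shende \cite{LS}. Theorem~\ref{thm: comparison}(2) is the analog of a theorem on Chen-Khovanov algebras, conjectured in \cite{AGW} and proved in \cite{BPW}. On a general surface the additional issue is that a cup has to be joined to $\partial S$ by a path, and Proposition~\ref{prop: cup} shows that this path does not matter.
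\end{rmk}

\begin{rmk}
We do not prove the conjectures of \cite{CHT} in their literal form. Our categories are not compared with those defined by holomorphic curves. In a closed fibered $3$-manifold we obtain an invariant of links in the complement of a section, and we do not claim invariance when $\ell$ crosses the section. We also do not identify the Euler characteristic in Theorem~\ref{thm: grading} with the series of \cite{Pa}.
\end{rmk}

\section{Modules over the nilHecke category}\label{sec: modules}

This section fixes the language in which surfaces will be glued and proves two lemmas which are used throughout.

\subsection{Modules and gluing}

The nilHecke algebra $\NH_k$ is the algebra of operators on $\F[x_1,\dots,x_k]$ generated by the {\em dots} $x_i$ and the {\em crossings} $\psi_i=(x_i+x_{i+1})^{-1}(1+s_i)$. It is free over the polynomial ring on the elements $\psi_g$, $g\in S_k$, and free on either side over each Young subalgebra. It is a matrix algebra over the symmetric polynomials \cite{La}. Let $\cU$ be the monoidal category with objects $E^k$, $k\geq0$, and endomorphism algebras $\NH_k$. Reversing the order of the strands identifies left and right $\cU$-modules.

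By a {\em category} we mean a small $\Lambda$-linear dg category which is a direct sum of subcategories indexed by an integer, the {\em weight}. We work up to Morita equivalence, so a category is not distinguished from its category of perfect modules. We write $\Hom(X,Y)$ for the morphism complex and $H^*(X,Y)$ for its cohomology. Tensor products are taken over $\F$, with $\Lambda$ acting through $e_r\mapsto\sum e_i\otimes e_{r-i}$. This gives a symmetric monoidal $\infty$-category whose colimits are computed on the underlying $\F$-linear categories. In it $\cU$ is an algebra, where $E^k$ has weight $k$ and $\Lambda$ acts by symmetric polynomials in the dots.

A {\em module} with a finite set $P$ of {\em sides} is a module over $\cU^{\otimes P}$. In particular it has commuting endofunctors $E_s$, $s\in P$. {\em Morphisms} of modules may shift the weight by a constant. The category $\cU$ is itself a module with two sides, which are exchanged by reversal. To {\em glue} two sides of a module is to take its tensor product with this module over $\cU\otimes\cU$. We write $\cN\boxtimes\cM$ when sides of $\cN$ are glued to sides of $\cM$; it is generated by the objects $N\boxtimes X$.

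We use the following standard facts on relative tensor products and relative adjunctions; see \cite[Sections 4.4 and 7.3.2]{Lu}.
\be
\item Gluing is functorial, gluings at disjoint pairs of sides commute, and $\cU$ is a unit. Gluing commutes with passing to opposite categories.
\item The Verdier quotient of a module by a submodule is a module, with the usual universal property.
\item If the right adjoint of a morphism commutes with the $E_s$ via the canonical maps, then the adjunction is an adjunction of modules, and it is preserved by gluing. The same holds after ind-completion.
\ee
All of this also makes sense for {\em ungraded} categories, i.e., dg categories over $\F[u^{\pm1}]$ with $\deg u=1$, and for categories with an additional $q$-grading, where $\deg_qx_i=2$ and $\deg_q\psi_i=-2$. Forgetting a grading commutes with gluing.

\subsection{Morphisms defined in degree zero}

\begin{lemma}\label{lemma: truncation}
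Let $\cK$ be a full subcategory of a module $\cM$ which is stable under the $E_s$.
\be
\item Suppose $H^{<0}(X,Y)=0$ for $X,Y\in\cK$, and let $\cH$ be an ordinary $\Lambda$-linear module category. Up to isomorphism, morphisms $\cH\to\cM$ which take the objects of $\cH$ into $\cK$ correspond bijectively to ordinary module functors $\cH\to H^0\cK$.
\item Suppose $\cG\subset\cK$ generates $\cM$ and $H^*(G,X)$ lies in degree zero for $G\in\cG$, $X\in\cK$. Then (1) applies, a morphism in $H^0\cK$ is determined by its action on the spaces $H^0(G,-)$, and $H^0\cK\to\cM$ is a Verdier quotient.
\ee
\end{lemma}

\begin{proof}
(1) The truncation $\tau_{\leq0}$ of morphism complexes is right adjoint to the monoidal inclusion of nonpositively graded categories. Hence it induces a right adjoint on modules, and $\tau_{\leq0}\cK\simeq H^0\cK$.

(2) The equivalence of $\cM$ with $\op{Perf}(H^0\cG)$ takes the objects of $\cK$ to ordinary modules. This gives the first two assertions. The inclusion $H^0\cG\subset H^0\cK$ induces a fully faithful left adjoint to $\op{Perf}(H^0\cK)\to\cM$, which gives the third.
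\end{proof}

\subsection{Morphism spaces after gluing}

Let $Q$ be a set of sides of $\cM$. For a monomial $U$ in the $E_s$, $s\in Q$, let $\NH_U$ be the corresponding tensor product of nilHecke algebras. Borrowing a term from \cite{BS}, we call an object $X$ {\em atomic} for $Q$ if, for all $s\in Q$, $U$ and $Y$, the map
$$\Hom(UX,Y)\otimes_{\NH_U}\NH_{E_sU}\to\Hom(E_sUX,E_sY),\qquad f\otimes g\mapsto E_s(f)g,$$
is a quasi-isomorphism, and $H^*(UX,E_sY)=0$ whenever $U$ does not involve $E_s$. It suffices to check this on generators $Y$.

\begin{lemma}\label{lemma: gluing}
Glue a module $\cN$ to $\cM$ along $Q$.
\be
\item If $X$ is atomic, composition gives a quasi-isomorphism
$$\textstyle\bigoplus_U\Hom(UX,Y)\otimes^{L}_{\NH_U}\Hom(N,UN')\to\Hom(N\boxtimes X,N'\boxtimes Y).$$
\item Suppose $\cM$ is generated by the objects $UX_j$, where $X_j$ is atomic of weight $j$. Then $(\cN\boxtimes\cM)_k$ has a semiorthogonal decomposition with components $\cN_{k-j}\otimes\End(X_j)$.
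\ee
\end{lemma}

\begin{proof}
After ind-completion, the morphism $\cU^{\otimes Q}\to\cM$, $U\mapsto UX$, has the right adjoint $Y\mapsto(U\mapsto\Hom(UX,Y))$. Atomicity says exactly that this adjoint commutes with the $E_s$. Gluing the adjunction to $\cN$ gives (1). For $X=X_j$ and $Y=X_{j'}$, only monomials of weight $j'-j$ contribute. There are none if $j'<j$, and only $U=1$ if $j'=j$. This gives (2).
\end{proof}

\subsection{Regrading}

For $d\in\Z^P$, let $\cM^d$ be $\cM$ with $E_s$ replaced by $E_s[d_s]$; there are no signs over $\F$. If all $d_s$ equal $c$, then shifting weight $k$ by $[ck]$ is an isomorphism $\cM\cong\cM^d$. Let $\Mod(P)$ be the ordinary category whose objects are modules and whose arrows from $\cM$ to $\cN$ are morphisms $\cM\to\cN^d$, for any $d$, taken up to isomorphism, overall shift and the isomorphisms just described.

Any arrow has a representative with $d_s=0$ at a chosen side $s$. Hence gluing two modules along a single side is functorial on $\Mod$. An arrow in $\Mod(P)$ determines an isomorphism class of morphisms of the underlying ungraded modules, and these can be glued in any pattern.

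\part{Surface categories}

\section{The local model}\label{sec: local}

In this section we define the module $\cP_m$ of an $m$-gon and study its behavior under gluing and rotation.

\subsection{The strands category $\cB_m$}

\begin{defn}
Let $\cB_m$ be the ordinary module category with sides $1,\dots,m$ generated by an object $v$ and by {\em chords} $\alpha_i:E_iv\to E_{i+1}v$, $1\leq i<m$, subject to:
\be
\item[(B1)] $\alpha_ix=x\alpha_i$ and $\alpha_{i+1}\alpha_i=0$ on $E_iv$;
\item[(B2)] $\alpha_i\alpha_i\psi=\psi\alpha_i\alpha_i$ on $E_i^2v$;
\item[(B3)] $\alpha_{i+1}\psi\alpha_i=\alpha_i\alpha_{i+1}$ on $E_iE_{i+1}v$;
\item[(B4)] $\alpha_i\alpha_j=\alpha_j\alpha_i$ on $E_iE_jv$, for $|i-j|\geq2$.
\ee
\end{defn}

An object $X=E_1^{a_1}\cdots E_m^{a_m}v$ has $a_i$ strands on side $i$, ordered from the outermost (added last) to the innermost. Write $X\cdot i$ for $X$ with an extra innermost strand on side $i$. The module structure produces maps $X\cdot i\to X\cdot(i+1)$, still called $\alpha_i$, which commute with $\NH_X=\otimes_i\NH_{a_i}$. The relations are to be read in this sense, with $\psi$ the crossing of the two innermost strands on a side.

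Let $X$ and $Y$ have the same weight, with $a_i$ and $b_i$ strands on side $i$, and put $r_i=\sum_{j\leq i}(a_j-b_j)$. If $0\leq r_i\leq a_i$ for all $i$, define
$$\theta=\alpha_1^{r_1}\cdots\alpha_{m-1}^{r_{m-1}}:X\to Y.$$
Let $\NH_\mu=\otimes_i(\NH_{a_i-r_i}\otimes\NH_{r_i})$, acting on the blocks of strands which stay and which move. It is a Young subalgebra of both $\NH_X$ and $\NH_Y$, the order in each moving block being reversed. By (B1) and (B2) it commutes with $\theta$.

\begin{lemma}\label{lemma: basis}
If $\theta$ is defined, then $\NH_Y\otimes_{\NH_\mu}\NH_X\to\cB_m(X,Y)$, $f\otimes g\mapsto f\theta g$, is an isomorphism. Otherwise $\cB_m(X,Y)=0$.
\end{lemma}

\begin{proof}
To prove spanning, we show that the spaces $\NH_Y\theta\NH_X$ are preserved by composition with $\alpha_i$. On side $i$ of the target of $\theta$ there are $p=a_i-r_i$ strands which stayed, followed by $r=r_{i-1}$ strands which arrived. As a bimodule over $\NH_{p+r-1}\otimes\NH_1$ and $\NH_p\otimes\NH_r$, the algebra $\NH_{p+r}$ is generated by the double coset representatives $1$ (if $r>0$) and $\psi_{p+r-1}\cdots\psi_p$ (if $p>0$). The first subalgebra commutes with $\alpha_i$ and the second with $\theta$. By (B4), (B1), and $r$ applications of (B3),
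\begin{equation}\label{eq: rewrite}
\alpha_i\theta=0\ \ (r>0),\qquad \alpha_i\psi_{p+r-1}\cdots\psi_p\theta=\theta'\ \ (p>0),
\end{equation}
where $\theta'$ has $r_i$ increased by one. This proves spanning.

For independence we construct a representation. Assign to $X$ one copy of the field of rational functions in its dots for each way of declaring its strands {\em fresh} or {\em used}. Permutations act on both the variables and the declarations, and this defines the action of $\NH_X$. Let $\alpha_i$ be zero if the innermost strand on side $i$ is used. Otherwise $\alpha_i$ moves that strand to side $i+1$, declares it used, and multiplies by $\prod(x+x')$. Here $x$ is the dot of the moving strand and $x'$ runs over the other dots on side $i+1$.

Relations (B1) and (B4) are immediate. In (B2), the factor produced by $\alpha_i\alpha_i$ is symmetric in the two moving strands. In (B3), the identity term of $\psi$ is killed by $\alpha_{i+1}$, and the denominator of the other term cancels the one extra factor produced by $\alpha_i$.

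The module $\NH_Y\otimes_{\NH_\mu}\NH_X$ is free over the polynomial ring. Over the fraction field it has a basis indexed by $S_Y\times_{S_\mu}S_X$, where $S_X,S_Y,S_\mu$ are the Young subgroups. This is the set of bijections of strands in which each strand stays on its side or moves to the next one. On the summand where all strands are fresh, the basis elements act by nonzero multiples of distinct field isomorphisms. Hence they are independent.
\end{proof}

\begin{lemma}\label{lemma: exact}
The following sequences of compositions with chords are exact, the first if $X$ has no strand on side $m$, and the second if $Y$ has no strand on side $1$:
\begin{gather*}
0\to\cB_m(X,Y\cdot1)\to\cdots\to\cB_m(X,Y\cdot m)\to0,\\
0\to\cB_m(X\cdot m,Y)\to\cdots\to\cB_m(X\cdot1,Y)\to0.
\end{gather*}
\end{lemma}

\begin{proof}
The two double cosets above give a sub-bimodule $K_i\subset\cB_m(X,Y\cdot i)$ over $\NH_Y\otimes\NH_1$ and $\NH_X$, generated by $\theta$, and a quotient $D_i$, generated by $\psi_{p+r-1}\cdots\psi_p\theta$. Here $K_i=0$ if $r=0$, and $D_i=0$ if $p=0$. By Lemma~\ref{lemma: basis} both are free over the polynomial ring. Their ranks count the bijections in which the extra strand comes from side $i-1$ and side $i$, respectively. By \eqref{eq: rewrite}, $\alpha_i$ kills $K_i$ and maps $D_i$ onto $K_{i+1}$. These have equal rank, so $D_i\cong K_{i+1}$. Finally $K_1=D_m=0$. The second sequence follows from the isomorphism $\cB_m^{\op{op}}\cong\cB_m$ which reverses the order of the sides.
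\end{proof}

\subsection{The polygon module $\cP_m$}

\begin{defn}
The module $\cP_m$ is the quotient of $\cB_m$ by the submodule generated by the complex $E_1v\to\cdots\to E_mv$. We write $\cO=\cP_1$; this is $\op{Perf}\F$ with $E=0$.
\end{defn}

The objects with no strand on a chosen side generate $\cP_m$, by induction on the number of strands on that side. By Lemma~\ref{lemma: exact},
\begin{equation}\label{eq: hom}
H^*_{\cP_m}(X,Y)=\cB_m(X,Y)
\end{equation}
if $X$ has no strand on side $m$, or if $Y$ has no strand on side $1$.

\begin{lemma}\label{lemma: recognition}
Let $\cM$ be a module with $m\geq2$ sides. Suppose given an object $v$ on which the $e_r$ act by zero, and classes $\alpha_i\in H^0(E_iv,E_{i+1}v)$ satisfying (B1)--(B4). Assume that:
\be
\item the objects $X$ with no strand on side $m$ generate $\cM$;
\item for such $X$, the map $\cB_m(X,Y)\to H^*(X,Y)$ is bijective when $Y$ has no strand on side $m$ and when $Y=E_mv$.
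\ee
Then there is an isomorphism $\cP_m\cong\cM$ which preserves $v$ and the chords.
\end{lemma}

\begin{proof}
By (2), the objects $E_iv$ are ordinary modules over the generators, and the chords form an exact sequence. Split it into exact triangles $Z_i\to E_iv\to Z_{i+1}$, with $Z_2=E_1v$ and $Z_m=E_mv$. Apply a monomial in the $E_s$ and then $\Hom(X,-)$. By Lemma~\ref{lemma: exact} and induction on the number of strands of $Y$ on side $m$, assumption (2) holds for all $Y$.

Lemma~\ref{lemma: truncation} now gives a morphism $\cB_m\to\cM$. It kills the complex $E_1v\to\cdots\to E_mv$, whose image is orthogonal to the generators. The induced morphism from $\cP_m$ is an equivalence by \eqref{eq: hom}.
\end{proof}

For example, taking $\alpha_1=\id$ gives $\cP_2\cong\cU$.

\begin{lemma}\label{lemma: atomic} $\mbox{}$
\be
\item In $\cP_m$, $m\geq2$, an object with no strand on sides $1$ and $m$ is atomic for side $1$.
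\item If a module $\cN$ is glued to side $3$ of $\cP_3$, then
$$\Hom(N\boxtimes E_2^iv,N'\boxtimes E_2^lv)\simeq\Hom(E^{i-l}N,N')\otimes_{\NH_{i-l}}\NH_i,$$
which is zero if $i<l$. In particular $N\boxtimes v$ is atomic for side $2$.
\ee
\end{lemma}

\begin{proof}
(1) No strand arrives on side $1$. Hence, if $Y$ has no strand there, Lemma~\ref{lemma: basis} gives $\cB_m(E_1^iX,E_1^lY)=\cB_m(E_1^{i-l}X,Y)\otimes_{\NH_{i-l}}\NH_i$. Now use \eqref{eq: hom}.

(2) Apply (1) and Lemma~\ref{lemma: gluing}(1) to the opposite categories.
\end{proof}

\begin{prop}\label{prop: add triangle}
Gluing side $m$ of $\cP_m$ to side $1$ of $\cP_3$ gives $\cP_{m+1}$, for all $m\geq1$.
\end{prop}

\begin{proof}
Let $\alpha',\beta'$ be the chords of $\cP_3$. In the glued module take the chords $\alpha_1,\dots,\alpha_{m-2},\alpha'\alpha_{m-1},\beta'$; if $m=1$, take only $\beta'$. Morphisms in different tensor factors commute, so each relation follows from the corresponding relations in the factors. For instance, on two strands $(\alpha'\alpha_{m-1})^2=\alpha'\alpha'\alpha_{m-1}\alpha_{m-1}$, which commutes with $\psi$, and $\beta'\psi\alpha'\alpha_{m-1}=\alpha'\beta'\alpha_{m-1}=\alpha'\alpha_{m-1}\beta'$.

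The objects $X\boxtimes E_2^jv$, where $X$ has no strand on side $m$, generate. By Lemmas~\ref{lemma: gluing} and \ref{lemma: atomic}, the morphism space from $X\boxtimes E_2^jv$ to $Y\boxtimes E_2^{j+r}v$ is
$$\NH_{j+r}\otimes_{\NH_r}\cB_m(X,E_m^rY).$$
By Lemma~\ref{lemma: basis} this is the corresponding space in $\cB_{m+1}$, with $\theta$ going to $1\otimes\theta$. The same lemmas show that the only nonzero morphism space from a generator to $v\boxtimes E_3v$ is $\F[x]\beta'$. Now apply Lemma~\ref{lemma: recognition}.
\end{proof}

\subsection{Rotation}

We will often use the fact that $1$ is the only unit of a polynomial ring over $\F$. In particular, a free module of rank one over such a ring has a unique generator.

\begin{prop}\label{prop: rotation}
For $m=3,4$, the module obtained from $\cP_m$ by cyclically renumbering the sides is isomorphic to $\cP_m$ in $\Mod$.
\end{prop}

\begin{proof}
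We apply Lemma~\ref{lemma: recognition} to the sides $2,\dots,m,1$, with $E_1$ replaced by $E_1[m-2]$. We have $H^*(E_iv,E_1v)=0$ for $1<i<m$. Therefore $H^*(E_mv,E_1v)$ is free over $\F[x]$ on a class of degree $m-2$, which we take as the new chord. Assumptions (1) and (2) follow from \eqref{eq: hom}. It remains to verify the relations.

\step{1} $m=3$. Call the sides $a,b,c$, and write $bc$ for $E_bE_cv$, etc. The chords form an exact triangle $a\stackrel\alpha\to b\stackrel\beta\to c\stackrel\gamma\to a[1]$. Relation (B1) holds for $\gamma$ because $x=e_1$ is central. By \eqref{eq: hom},
$$H^*(ab,aa)=H^*(bb,aa)=H^*(bc,bb)=H^*(cc,bb)=H^*(cc,bc)=0.$$
The triangle $ab\to bb\to bc$ then gives $H^*(bc,aa)=H^*(cc,ab)=0$.

For (B3), these vanishings show that composition with $\gamma$ and then $\beta$ gives isomorphisms $H^*(bc,bc)\cong H^*(bc,ba[1])\cong H^*(bc,ca[1])$. Thus $\beta\gamma$ freely generates the last space over $\F[x_1,x_2]$. The triangle $cb\to cc\to ca[1]$ identifies the same space with $\NH_2\beta/\F[x_1,x_2]\beta$. Hence $\gamma\psi\beta$ is also a generator, and $\gamma\psi\beta=\beta\gamma$.

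For (B2), the vanishings show that $\gamma\gamma$ freely generates $H^*(cc,aa[2])$ both as a left and as a right $\NH_2$-module. It therefore defines an automorphism of $\NH_2$ which exchanges $x_1$ and $x_2$. An element $g\in\NH_2$ with $gx_1=x_2g$ and $gx_2=x_1g$ equals $g(1)s_1$, so $s_1$ is the only unit with this property. The automorphism thus fixes $s_1=1+(x_1+x_2)\psi$, and hence it fixes $\psi$.

This proves the case $m=3$. The rotation takes $(\alpha,\beta,\gamma)$ to $(\beta,\gamma,\alpha)$, so the relations hold for the pair $(\gamma,\alpha)$ as well.

\step{2} $m=4$. Write $\cP_4=\cP_3\boxtimes\cP_3$, with chords $\alpha,\beta,\gamma$ and $\alpha',\beta',\gamma'$ in the two factors. The chords of $\cP_4$ are $\alpha,\alpha'\beta,\beta'$. The new chord is $\gamma\gamma'$, since $H^*(E_4v,E_iv)=0$ for $i=2,3$. Relations (B1)--(B3) follow from Step 1, as in Proposition~\ref{prop: add triangle}. For (B4), we use (B3) once in each factor:
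$$\gamma\gamma'\alpha'\beta=\gamma\alpha'\psi\gamma'\beta=\alpha'\gamma\psi\beta\gamma'=\alpha'\beta\gamma\gamma'.$$
\end{proof}

\section{One marked point}

Let $\cV$ be the ordinary module category with one side generated by an object $v$, subject to $x=0$ on $Ev$. For $k\geq2$ the innermost dot generates the unit ideal of $\NH_k$, because $\psi x\psi=\psi$ and $1=\psi x_1+x_2\psi$ on two strands. Hence $E^2v=0$, while $v$ and $Ev$ have endomorphism algebra $\F$. We assign $\cV$ to the monogon with one marked point.

\subsection{The marked bigon}

Let $\cW$ be the result of gluing $\cV$ to side $a$ of $\cP_3$.

\begin{prop}\label{prop: bigon}
The module $\cW$ is isomorphic to the module obtained from it by exchanging the sides $b$ and $c$.
\end{prop}

\begin{proof}
The objects $b^k$ and $b^{k-1}a$ generate $\cW_k$, and hence so do $b^k$ and $b^{k-1}c$. Let $Y=b^ic^j$ with $i+j=k$. By Lemma~\ref{lemma: gluing},
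$$H^*(b^k,Y)=\cB_3(b^k,Y)=\theta\NH_k,\qquad H^*(b^{k-1}a,Y)=\cB_3(b^{k-1}a,Y)/x,$$
where $x$ is the dot on $a$. By Lemma~\ref{lemma: exact}, $H^*(b^{k-1}c,Y)$ then lies in degree zero, and composition with $\beta$ identifies it with
$$\cB_3(b^{k-1}c,Y)\beta+\cB_3(b^k,Y)x\subset\cB_3(b^k,Y).$$
In particular there is $\bar\beta:c\to b$ with $\bar\beta\beta=x$.

Lemma~\ref{lemma: truncation}(2) applies to $\cK=\{b^ic^j\}$. For $f$ in $H^0\cK$, define $\widehat f\in\NH_k$ by $f\theta=\theta\widehat f$. This is a faithful module functor $H^0\cK\to\cU$, which takes $\beta$ to $1$ and $\bar\beta$ to $x$. Let $\cH\subset H^0\cK$ be the submodule generated by $\beta$ and $\bar\beta$. We have shown that $\cH(X,Y)=H^*(X,Y)$ for $X=b^k$ and $X=b^{k-1}c$. For $j\geq2$, the element $\beta\bar\beta=x$ generates the unit ideal of $\NH_j$, so in $\cH$ the object $b^ic^j$ is a retract of a sum of copies of $b^{i+1}c^{j-1}$. The equality therefore holds for all $X$, and $\cW\cong\cH$.

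Exchanging the sides replaces the values $(1,x)$ of $(\beta,\bar\beta)$ in $\cU$ by $(x,1)$. Conjugation by the product of the dots on side $c$ identifies the two resulting module categories.
\end{proof}

The category $\cH$ is Webster's algebra $\widetilde T^1$ with one red strand \cite{We}.

\subsection{Rigidity}\label{ssec: rigidity}

A {\em polygon} is an oriented disk with $m\geq1$ sides and at most one marked point. After choosing a first side, we assign to it $\cP_m$ if it is unmarked and $\cV\boxtimes\cP_{m+1}$ if it is marked.

\begin{prop}\label{prop: rigidity}
Up to a unique isomorphism in $\Mod$, the module of a polygon does not depend on the choice of first side, and agrees with the module glued from any subdivision of it into polygons by arcs joining its vertices.
\end{prop}

\begin{proof}
{\em Existence.} Unmarked bigons are units, and an unmarked monogon turns an adjacent triangle into a bigon by Proposition~\ref{prop: add triangle}. By the same proposition the other pieces may be subdivided. So it suffices to compare {\em triangulations}, whose pieces are unmarked triangles and marked monogons. Any two are related by flips of the diagonal of a quadrilateral and flips of the loop in a marked bigon. These do not change the module, by Propositions~\ref{prop: add triangle}, \ref{prop: rotation} and \ref{prop: bigon}.

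{\em Uniqueness.} Write the module as $\cM=\cN\boxtimes\cP_m$, where $\cN=\cO$ or $\cV$ is glued to side $1$. Put $t=E_1v$, which is zero if $\cN=\cO$. Let $\cK$ consist of the objects $Uv$ and $Ut$, where $U$ is a monomial in $E_2,\dots,E_m$. Let $\cG$ consist of those for which $U$ does not involve $E_m$.

By Lemmas~\ref{lemma: gluing} and \ref{lemma: atomic}, each morphism space from $\cG$ to $\cK$ is zero, or a morphism space of $\cB_m$, or the quotient of one by the dot on side $1$. Thus Lemma~\ref{lemma: truncation}(2) applies. Under the module structure these spaces are generated by the {\em basic chords}
$$\alpha_1:t\to E_2v,\qquad\alpha_i:E_iv\to E_{i+1}v,\qquad\alpha_i:E_it\to E_{i+1}t\qquad(2\leq i<m).$$
Each nonzero basic chord is the unique generator of its morphism space, which is $\F$ or $\F[x]$.

Let $\Phi:\cM\to\cM^d$ be an isomorphism. After a shift, $\Phi v\cong v$. The degrees of the chords force $d_2=\cdots=d_m$, so we may take $d=0$. Then $\Phi$ fixes the objects $E_iv$ and the chords between them. Starting from $Z_m=E_mv$, let $Z_i$ be the fiber of the lift of $\alpha_i$ to a map $E_iv\to Z_{i+1}$. This lift is unique, because the objects involved are ordinary $\cG$-modules and have no negative Ext groups. Since $Z_2=t$, we get $\Phi t\cong t$.

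Now $\Phi$ fixes all basic chords, hence all morphisms from $\cG$ to $\cK$, hence all of $H^0\cK$. By Lemma~\ref{lemma: truncation}, $\Phi\cong\id$.
\end{proof}

\section{The surface case}

\subsection{Proof of Theorem~\ref{thm: surface}}\label{ssec: surface}

Choose a {\em vertex} in each component of $\partial S\setminus\tau$. The vertices divide $\partial S$ into {\em sides}, one for each stop. A {\em dissection} $\ba$ is a finite set of arcs in $S\setminus\bx$, with endpoints at vertices and disjoint interiors in $\op{int}S$, which cuts $S$ into polygons, called {\em faces}. Let $\cC(\ba)$ be the ungraded module obtained by gluing the modules of the faces along the arcs.

An arc is {\em removable} if it separates two distinct faces which together contain at most one marked point. By Proposition~\ref{prop: rigidity}, removing it gives a canonical isomorphism of glued modules, and the result of removing several arcs does not depend on the order.

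\begin{claim}\label{claim: coherent}
There is a module $\cC(S,\bx)$, with isomorphisms $\cC(\ba)\cong\cC(S,\bx)$ for all $\ba$, which are compatible with removals and isotopies.
\end{claim}

\begin{proof}
First consider {\em reduced} dissections, whose arcs are nontrivial, not parallel to a side, and pairwise nonisotopic. It suffices to show that their isotopy classes form a contractible poset. If $(S,\bx)$ is a polygon, the empty dissection is a least element.

Otherwise we use Hatcher's theorem \cite{Ha}: the complex of systems of essential arcs in a compact connected orientable surface, with endpoints in a nonempty finite set $V$ of boundary points, is contractible, unless the surface is a disk, or an annulus with $V$ in one boundary component. We regard marked points as boundary circles without vertices, so that the exceptions are our polygons. If a system is not a dissection, its link is a join of arc complexes of which one is contractible. Deleting such systems from the poset, in order of increasing size, therefore does not change its homotopy type.

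We treat general dissections by induction on the number of arcs. If $\ba$ is not reduced, then some face $\Pi$ is an unmarked monogon or bigon. We define the isomorphism by removing an arc $\delta$ of $\partial\Pi$. Let $\delta'$ be any other removable arc. If $\delta'\not\subset\partial\Pi$, then $\delta$ and $\delta'$ can both be removed, and compatibility with $\delta'$ follows by induction. Otherwise $\Pi$ is a bigon with sides $\delta,\delta'$. The two removals then give isotopic dissections, and the two isomorphisms agree because they are the left and right unit isomorphisms of $\cU$.
\end{proof}

A diffeomorphism $h$ identifies $\cC(\ba)$ with $\cC(h\ba)$. By Claim~\ref{claim: coherent} this defines $h_*$, and (1) follows. If $S$ is cut along arcs joining vertices, dissections of the pieces give a dissection of $S$, compatibly with removals and isotopies. This gives (2). \qed

\begin{rmk}\label{rmk: flips}
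The proof also shows that any two triangulations of $(S,\bx)$ are related by flips. If $S$ is a disk, all gluings are along trees, so the construction takes place in $\Mod$ and cohomological degrees are retained.
\end{rmk}

\subsection{Finiteness}

For a $\Lambda$-linear endofunctor $F$ of a category $\cC$, let $HH_*(\cC,F)$ be the Hochschild homology over $\F$ of the bimodule $\Hom(-,F-)$. It is a $\Lambda$-module via the center of $\cC$. For $F:\cC\to\cC'$ and $G:\cC'\to\cC$ there is the trace isomorphism
\begin{equation}\label{eq: trace}
HH_*(\cC,GF)\cong HH_*(\cC',FG),
\end{equation}
since both sides are computed by the two-sided tensor product of the two bimodules. It is $\Lambda$-linear because the left and right actions of $\Lambda$ agree on each bimodule.

\begin{prop}\label{prop: finite}
For any $\Lambda$-linear endofunctor $F$ of $\cC_k(S,\bx)$, the $\Lambda$-module $HH_*(\cC_k(S,\bx),F)$ is noetherian.
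\end{prop}

\begin{proof}
By Lemma~\ref{lemma: atomic}, Lemma~\ref{lemma: gluing}(2) applies to each of the following operations:
\be
\item[(a)] adding a stop, by gluing $\cP_3$ along side $1$, with $X_j=E_2^jv$;
\item[(b)] adding a marked point, by gluing along side $2$ a copy of $\cP_3$ which has $\cV$ on side $3$, with $X_0=v$ and $X_1=E_3v$;
\item[(c)] attaching a band. The band consists of two copies of $\cP_3$ joined along their sides $3$. It is attached along their sides $2$, and $X_j=E_3^jv\boxtimes v$.
\ee
In each case $\End(X_j)$ is $\F$ or $\NH_j$.

After adding enough stops, $(S,\bx)$ is obtained from the unmarked monogon by these operations. The resulting category $\cC^+_k$ has a finite semiorthogonal decomposition whose components are $\op{Perf}R$, for polynomial rings $R$ which are finite over $\F[e_1,\dots,e_k]$. By (a), $\cC_k(S,\bx)$ is a retract of $\cC^+_k$, so by \eqref{eq: trace} it suffices to treat $\cC^+_k$.

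The identity functor is an iterated extension of the projections to the components. Using \eqref{eq: trace} again, it suffices to treat $\op{Perf}R$. There Hochschild homology is computed by a finite Koszul complex on the perfect $R$-module $F(R)$.
\end{proof}

\part{Khovanov homology of a link in a fibered $3$-manifold}

\section{Two marked points}\label{sec: two}

Let $\cN_n$ be the module of the disk with one side and $n$ marked points. In this section we find the cup, the cap and the crossing in $\cN_2$.

\subsection{The matching sphere}

We obtain $\cN_2$ by gluing $\cV$ to sides $2$ and $3$ of $\cP_3$. Write $E=E_1$, and define the {\em thimbles} $t_1=E_2v$ and $t_2=E_3v$ and their product $t_{12}=E_2E_3v$. By Lemmas~\ref{lemma: gluing} and \ref{lemma: atomic}(2), the objects $v,t_1,t_2,t_{12}$ generate, each has endomorphism algebra $\F$, and
$$H^*(t_2,t_1)=0,\qquad H^*(t_1,t_2)=H^*(\F\otimes^L_{\F[x]}\F)=\F\alpha\oplus\F\xi.$$
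Here $\alpha$ is the chord, of degree $0$, and $\deg\xi=-1$. The object $Ev$ is the fiber of $\alpha$. We define
$$L=\op{Cone}(\xi:t_1[1]\to t_2).$$

Every object $X$ of weight one is the cone of a map $A\alpha+B\xi:V_1\otimes t_1\to V_2\otimes t_2$, where $V_1,V_2$ are finite-dimensional graded vector spaces. Computing with these cones gives
\begin{equation}\label{eq: L}
H^*(L,L)=\F\oplus\F[-2],\quad H^*(L,Ev)=H^*(Ev,L)=0,\quad\dim H^*(L,t_i)=1.
\end{equation}
Moreover $H^*(Ev,t_1)$ is spanned by the projection $p$, and $H^*(t_1,Ev)$ by the composite $\iota:t_1\stackrel\xi\to t_2[-1]\to Ev$. The space $H^*(Ev,Ev)$ has basis $1,\iota p$. All of these have degree zero.

\begin{lemma}\label{lemma: sphere} $\mbox{}$
\be
\item The dot on $Ev$ is $\iota p$, and $E(\iota p)\neq0$. Also $EL=0$.
\item If $X$ has weight one, $H^*(Ev,X)=0$ and $\dim H^*(X,X)=2$, then $X$ is a shift of $L$.
\ee
\end{lemma}

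\begin{proof}
(1) Since $E_2^2v=E_3^2v=0$, the exact triangles of $\cP_3$ give $Et_1\cong t_{12}[-1]$ and $Et_2\cong t_{12}$. Thus $E\alpha=0$ for degree reasons, and $E^2v\cong t_{12}[-1]^{\oplus2}$ is nonzero. The inner dot $E(x)$ on $E^2v$ is not a scalar, since otherwise $\psi=\psi E(x)\psi=0$ and hence $1=0$. The dot $x=e_1$ on $Ev$ is nilpotent, because $e_1$ vanishes on the thimbles. It follows that $x=\iota p$ and $E(\iota p)\neq0$. Hence $E\xi$ is a nonzero endomorphism of $t_{12}$, and its cone vanishes.

(2) Up to shift, $\Hom(Ev,X)$ is the cone of $B$. So $B$ is invertible, and $\End(X)$ is computed by the two-term complex $[B^{-1}A,-]:\End V_1\to\End V_1$. Its cohomology has dimension at least $2\dim V_1$. Hence $\dim V_1=1$, and $A=0$ for degree reasons.
\end{proof}

\subsection{The cup, the cap and the half twist}

By Lemmas~\ref{lemma: sphere}(1) and \ref{lemma: truncation}(1), there is a unique morphism
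$$\cup:\cO\to\cN_2,\qquad v\mapsto L.$$
Its right adjoint $\cap=\Hom(L,-)$ commutes with $E$, because $H^*(L,Ev)=0$. Hence $\cap$ is also a morphism of modules. The mapping class group of the disk with two marked points is generated by a half twist $\sigma$. We choose its direction so that it takes the monogon around the first point to the monogon around the second. Then $\sigma_*t_1\cong t_2$ up to shift.

\begin{prop}\label{prop: twist}
In $\Mod$ we have $\sigma_*\circ\cup=\cup$ and $\sigma_*=\op{Cone}(\cup\cap\to\id)$.
\end{prop}

\begin{proof}
The equivalence $\sigma_*$ preserves $v$ and $Ev$ up to shift. By Lemma~\ref{lemma: sphere}(2), $\sigma_*L$ is a shift of $L$. This gives the first identity.

Let $\Theta$ be the cone of the counit. It is the identity in weights $0$ and $2$, and $\Theta t_1=\op{Cone}(L[-2]\to t_1)=t_2[-1]$. So $\Phi=\sigma_*^{-1}\Theta$ is represented by an endomorphism of $\cN_2$ which fixes $v$, takes $t_1$ to a shift of itself, and is an equivalence in weight two. The shift is zero, because $Et_1$ is a summand of $E^2v$.

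Consider $\cK=\{v,Ev,t_1,E^2v,Et_1,0\}$. It generates $\cN_2$, and its morphism spaces lie in degree zero. The algebra $\NH_2$ maps onto the matrix algebra $H^0(E^2v,E^2v)$, and $Ep$ and $E\iota$ are nonzero. Hence $p$ and $\iota$ generate $H^0\cK$ as a module category. Since $\Phi(Ep)$ and $\Phi(E\iota)$ are nonzero, so are $\Phi p$ and $\Phi\iota$. Thus $\Phi p=p$ and $\Phi\iota=\iota$, and Lemma~\ref{lemma: truncation} gives $\Phi\cong\id$.
\end{proof}

\section{Tangles and links}

We now transport the cup and the cap to an arbitrary surface and prove Theorems~\ref{thm: tangle} and \ref{thm: link}.

\subsection{The cup along an arc}

Let $\lambda\subset\op{int}S$ be an embedded arc with $\lambda\cap\bx=\partial\lambda$, and put $\bx'=\bx\setminus\partial\lambda$. Choose a loop at a vertex which bounds a disk $D$ containing $\lambda$ and no point of $\bx'$. Cutting along this loop and applying $\cup$ in $D$ gives
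$$\cup_\lambda:\cC(S,\bx')=\cO\boxtimes\cC(S\setminus D,\bx')\to\cN_2\boxtimes\cC(S\setminus D,\bx')=\cC(S,\bx).$$
Applying $\cap$ in $D$ gives its right adjoint $\cap_\lambda$.

\begin{prop}\label{prop: cup}
Up to isomorphism, $\cup_\lambda$ and $\cap_\lambda$ depend only on the isotopy class of $\lambda$.
\end{prop}

\begin{proof}
By uniqueness of adjoints it suffices to treat the cup. Proposition~\ref{prop: twist} shows that the identification of $D$ with the standard disk is irrelevant.

To compare two choices of $D$, collapse $\lambda$ to a marked point and complete each loop to a triangulation. By Remark~\ref{rmk: flips} the triangulations are related by flips, and a flip which changes $D$ takes place in a bigon. By Theorem~\ref{thm: surface}(2) we may therefore assume that $S$ is a disk with two sides $b,c$, that $\bx=\partial\lambda$, and that $D,D'$ are based at the two vertices. We must compare the two arrows $\Phi,\Phi':\cP_2\to\cC(S,\bx)$ in $\Mod$.

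Use $D$ to write $\cC(S,\bx)=\cN_2\boxtimes\cP_3$, glued along side $a$. By Lemma~\ref{lemma: gluing}, the weight one part of $\cN_2$ embeds fully faithfully, and its image consists of the objects $X$ with $H^*(E_bv,X)=0$. In view of the triangle $Ev\to E_bv\to E_cv$, Lemma~\ref{lemma: sphere}(2) characterizes $L$, up to shift, as the object $X$ of weight one with
$$H^*(E_bv,X)=H^*(E_cv,X)=0,\qquad\dim H^*(X,X)=2.$$
These conditions do not mention $D$. After a shift we thus have $\Phi'v\cong\Phi v=L$.

The chord of $\cP_2$ is invertible, so $\Phi$ gives isomorphisms $E_b^iE_c^jL\cong E_b^{i+j}L$. By Lemma~\ref{lemma: gluing},
$$H^*(E_b^kL,E_b^kL)=\NH_k\otimes H^*(L,L).$$
Represent $\Phi'$ with $d_b=0$. It gives an isomorphism $E_bL\cong E_cL[d_c]$, and the formula forces $d_c=0$. The formula also shows that Lemma~\ref{lemma: truncation}(1) applies, so $\Phi$ and $\Phi'$ are determined by the images of the chord. These differ by a unit of $H^0(E_bL,E_bL)=\F[x]$, and are therefore equal.
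\end{proof}

\begin{prop}\label{prop: moves} $\mbox{}$
\be
\item Cups and caps along disjoint arcs commute.
\item If $\lambda$ and $\lambda'$ meet exactly in one common endpoint, then $\cap_{\lambda'}\cup_\lambda$ is the equivalence induced by sliding a marked point along $\lambda'\cup\lambda$.
\ee
\end{prop}

\begin{proof}
(1) Choose disks with disjoint interiors for the two arcs. The functors then act on different tensor factors.

(2) Enclose $\lambda\cup\lambda'$ in a loop at a vertex. This reduces the claim to $\cN_3$, with the three points in a row. Three disjoint monogons define thimbles $t_1,t_2,t_3$. Suppose that $\lambda$ joins the first two points and $\lambda'$ the last two. The functor $\cup_\lambda:\cV\to\cN_3$ takes $v$ to a cone on shifts of $t_1$ and $t_2$. By \eqref{eq: L}, $\cap_{\lambda'}t_2$ is a shift of $v$. The object $t_1$ has the factor $v$ in the disk around $\lambda'$, so $\cap_{\lambda'}t_1=0$.

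Hence, after a shift, $\cap_{\lambda'}\cup_\lambda$ is an endomorphism of $\cV$ which fixes $v$. It is the identity by Lemma~\ref{lemma: truncation}(1), and so is the slide by Proposition~\ref{prop: rigidity}. The case with $\lambda$ and $\lambda'$ exchanged is the same, with $t_3$ in place of $t_1$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm: tangle} and \ref{thm: link}}

\begin{proof}[Proof of Theorem~\ref{thm: tangle}]
Perturb $T$ so that the height is a Morse function with distinct critical values. Between critical levels $T$ is the trace of an isotopy of the marked points. Extend this to an isotopy of $S$ rel boundary, and use the equivalence induced by its final diffeomorphism. At a minimum or a maximum, use $\cup_\lambda$ or $\cap_\lambda$, where $\lambda$ is the projection of a short piece of $T$. Define $\cC(T)$ to be the composite. A cup raises $k$ by one and $|\bx|$ by two, and a cap does the opposite, so $2k-|\bx|$ is preserved.

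A generic isotopy of $T$ consists of isotopies through such Morse tangles, exchanges of two critical values, and births or deaths of a pair of critical points. Invariance under the first follows from Theorem~\ref{thm: surface}(1) and Proposition~\ref{prop: cup}. Invariance under the other two is Proposition~\ref{prop: moves}. Compatibility with composition and with diffeomorphisms is built into the definition.

Finally, an unoriented crossing can be moved and rotated so that it becomes the half twist $\sigma$ in a disk $D$ as above. Its resolutions then give $\id$ and $\cup\cap$. The exact triangle is obtained from Proposition~\ref{prop: twist} by gluing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: link}]
Changing the cutting fiber permutes the factors of $h_*\circ\cC(T)$ cyclically, and changing the trivialization of the cut manifold conjugates this functor. By \eqref{eq: trace}, neither affects \eqref{eq: def}. An isotopy of $\ell$ can be divided into short isotopies, during each of which $\ell$ stays transverse to some fiber. We cut along that fiber. After conjugating by the motion of $\bx$, the isotopy becomes an isotopy of tangles, and invariance follows from Theorem~\ref{thm: tangle}.

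Statement (1) is Proposition~\ref{prop: finite}. Statement (2) holds because Hochschild homology is exact in the bimodule. For (3), we have $k\geq0$ and $\cC_0(S,\bx)=\op{Perf}\F$, and a link transverse to all fibers acts by an equivalence.
\end{proof}

\section{Comparison with Khovanov homology}

In this section we prove Theorem~\ref{thm: comparison}. We work in the disk with one stop, keep the cohomological degree, and forget $\Lambda$. The $n$ marked points lie in a row, so $\cN_n$ is obtained by gluing $n$ copies of $\cV$ to $\cP_{n+1}$. A flat tangle is a word in the cups and caps $\cup_i,\cap_i$ between adjacent points. By Proposition~\ref{prop: twist}, the functor of a tangle diagram is the total complex of a cube of flat tangles whose edges are counits.

\subsection{Flat tangles}

For a closed flat diagram $C$, let $Z(C)$ be the cohomology of $\cC(C)(v)$. Let $R(C)$ be the tensor product of one copy of $\F[\eta]/\eta^2$ for each circle of $C$, with $\deg\eta=2$. Write $\Nat$ for the cohomology of the complex of natural transformations between morphisms of modules.

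\begin{lemma}\label{lemma: tqft}
The space $Z(C)$ is a free $R(C)$-module of rank one. If we identify it with $R(C)$ by its homogeneous generator, then each counit acts by Khovanov's merge or split map.
\end{lemma}

\begin{proof}
The cup lands in the full submodule generated by $L$, on which $E=0$. Hence $\Nat(\cup,\cup)=H^*(L,L)$. Gluing two one-sided modules to a triangle is an associative product with unit $\cO$, and Proposition~\ref{prop: moves}(2) says that $\cV$ is self-dual for this product. So acting on either leg gives ring isomorphisms from $\Nat(\id_{\cV},\id_{\cV})$ to $\Nat(\cup,\cup)$ and to $\Nat(\cap,\cap)$.

Thus $\Nat(\id_{\cV},\id_{\cV})=\F[\eta]/\eta^2$. The class $\eta$ acts in the same way on the two legs of a cup or a cap, because there is only one nonzero class of degree two. This defines the action of $R(C)$, which commutes with counits and with the isomorphisms of Proposition~\ref{prop: moves}. These isomorphisms reduce $C$ to a composite of copies of $\cap\cup=\End(L)\otimes\id$, which proves freeness.

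A counit relates diagrams with $c$ and $c+1$ circles. Its cone is the complex of a diagram with one crossing, which represents the unlink with $c$ components. By Theorem~\ref{thm: tangle} the cohomology of the cone has dimension $2^c$, so the counit has rank $2^c$. A merge is therefore surjective, and takes $1$ to $1$. A split is injective, and takes $1$ to a homogeneous element annihilated by $\eta_1+\eta_2$, where the indices refer to the two new circles. Such an element is a multiple of $\eta_1+\eta_2$, and injectivity forces equality.
\end{proof}

Let $\mathbf{BN}$ be Bar-Natan's $2$-category of flat tangles and dotted cobordisms over $\F$ \cite{BN}. Recall that $\mathbf{BN}(T,T')$ is free of rank one over $R(\overline TT')$, where $\overline TT'$ is the union of $T$ and $T'$ along their endpoints.

\begin{lemma}\label{lemma: BN}
There are isomorphisms $\mathbf{BN}(T,T')\cong\Nat(\cC(T),\cC(T'))$ which respect both compositions.
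\end{lemma}

\begin{proof}
On both sides, a closed component contributes a tensor factor $\F[\eta]/\eta^2$ to the $1$-morphism, and duality allows us to move all endpoints to the top. So we may assume that $T$ and $T'$ are composites of cups. Adjunction then gives $\Nat(\cC(T),\cC(T'))=Z(\overline TT')$, and we use the $R(\overline TT')$-linear isomorphism which matches the homogeneous generators.

Vertical composition is a sequence of counits, so it is preserved by Lemma~\ref{lemma: tqft}. By the same lemma the counit corresponds to the saddle. The unit corresponds to the birth, since it takes $1$ to $\id_L$. The adjunction and duality isomorphisms are homogeneous and $\eta$-linear, so they agree on the two sides. Under them, horizontal composition with a cup or a cap becomes vertical composition with a unit or a counit. Hence horizontal composition is preserved too.
\end{proof}

For a flat $(n,n)$-tangle $T$, put $Z(\widehat T)=HH_*(\cN_n,\cC(T))$, where $\widehat T$ denotes the annular closure.

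\begin{lemma}\label{lemma: annular}
The spaces $Z(\widehat T)$ and their saddle maps are isomorphic to those of annular Khovanov homology over $\F$, with $w$ as the annular degree.
\end{lemma}

\begin{proof}
The horizontal trace of $\mathbf{BN}$ is Bar-Natan's category of the annulus \cite{QR,BPW}. Hochschild homology, with the isomorphisms \eqref{eq: trace}, factors through the horizontal trace \cite{BPW}. By Lemma~\ref{lemma: BN}, $Z$ is thus a functor on the annular category. It takes the rotated tangle $S^1\times T$ to the map induced by $\cC(T)$ on Hochschild homology. By delooping and neck cutting, every object of the annular category is a sum of collections of parallel essential circles, and the morphisms between these are spanned by rotated flat tangles with dots. It suffices to compare the two theories on these.

By operation (b) in the proof of Proposition~\ref{prop: finite}, the products of thimbles $t_I$, $I\subset\{1,\dots,n\}$, form a full exceptional collection in $\cN_n$. Hence $HH_*(\cN_n)=(\F v_-\oplus\F v_+)^{\otimes n}$, where $t_I$ has $v_+$ in the positions in $I$. This space lies in degree zero, so dots act by zero. The cup inserts the class of $L$, which is $v_+\otimes v_-+v_-\otimes v_+$. By \eqref{eq: L} the cap takes $v_\pm\otimes v_\mp$ to $1$ and $v_\pm\otimes v_\pm$ to $0$. These are the formulas of annular Khovanov homology over $\F$ \cite{APS}.
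\end{proof}

\subsection{Proof of Theorem~\ref{thm: comparison}}

Present an annular link as the closure of a tangle diagram. The cube filtration gives a spectral sequence converging to \eqref{eq: def}. By Lemma~\ref{lemma: annular}, its first page is the annular Khovanov complex of the link or of its mirror, and these have homology of equal dimension in each annular degree. We prove that the higher differentials vanish by introducing a $q$-grading. Write $i$ for the cohomological degree at a vertex of the cube and $j$ for the $q$-degree.

Cutting along nested loops gives $\cN_n=\cO\boxtimes\cW\boxtimes\cdots\boxtimes\cW$. Each cup inserts the morphism $\Phi:\cU\to\cW\boxtimes\cW$ from the proof of Proposition~\ref{prop: cup}. For any $\delta\in\frac12\Z$, the model $\cH$ of $\cW$ has a $q$-grading with $\deg_q\beta=\delta$ and $\deg_q\bar\beta=2-\delta$. The thimbles in $\cW\boxtimes\cW$ are cones on chords, so they lift to $q$-graded objects. The classes $\alpha$ and $\xi$ span their cohomological degrees, so they are homogeneous, and $L$ lifts as well. By Lemma~\ref{lemma: sphere}(1), $\deg_q\xi-\deg_q\alpha=\deg_q(\iota p)=2$. Hence $H^*(L,L)$ lies in bidegrees $(0,0)$ and $(2,-2)$.

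The unique isomorphism $E_bL\to E_cL$ is homogeneous, of degree $2\delta$ plus a constant integer. Choose $\delta$ so that this degree is zero. Then $\Phi$ lifts by Lemma~\ref{lemma: truncation}, and so do its right adjoint, the counit, and the whole cube.

By Lemma~\ref{lemma: truncation}, a $q$-graded lift of the identity of $\cU$ or $\cW$ is a shift of the identity. This applies to the zigzags, and to the cone of the unit for a circle. Removing zigzags and circles, and using \eqref{eq: trace}, we conclude that each $Z(\widehat T)$ is supported on a single value of $i+j$. The edge maps are nonzero and preserve $i$ and $j$, so this value is the same at all vertices. The differential $d_r$ preserves $j$ and changes $i$ by $1-r$. It therefore vanishes for $r\geq2$, which proves (2).

For (1), move $\ell_0$ into $D\times[0,1]$, where $D$ is a disk bounded by a loop at a vertex, within a slab in which $\ell$ is vertical and disjoint from $D$. Its functor is then glued from an endomorphism of $\cO$. By the case $n=0$ of (2), this endomorphism is the tensor product with a complex whose cohomology is $Kh(\ell_0;\F)$. The resulting isomorphism is $\Lambda$-linear, since $\Lambda$ acts on Hochschild homology through the center of the category. \qed

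\section{Gradings}

In bordered Floer homology the strands algebra of a surface is graded by a noncommutative group \cite{LOT}. Guided by this, we construct our gradings on an abelian cover of $\cC(S,\bx)$.

\subsection{Labeled modules}

An orientation of a tangle gives signs to the marked points. Let $\cM$ be the module of a disk with $\nu$ positive points and set of sides $P$. Define the {\em labeled module}
$$\widetilde\cM=\textstyle\bigoplus_{f\in\Z^P}\cM_{|f|+\nu},\qquad|f|=\sum_sf_s,$$
where $E_s$ raises $f_s$ by one. When two sides $s,s'$ of a labeled module are glued, the sum $f_s+f_{s'}$ is still defined, and we keep only the summand on which it is zero. Comparing bar constructions term by term shows that, for gluing along a single side, $\widetilde\cN\boxtimes\widetilde\cM$ is the labeled module of $\cN\boxtimes\cM$.

Shifting the summand $f$ by $[\sum d_sf_s]$ identifies the labeled modules of $\cM$ and $\cM^d$. Hence an arrow in $\Mod$ which preserves $k-\nu$ induces a cohomologically graded morphism of labeled modules, defined up to an overall shift. This applies to the isomorphisms of Proposition~\ref{prop: rigidity} and to oriented cups and caps. Every relation used to prove isotopy invariance was an identity in $\Mod$ for a disk. The same proofs therefore give $\Z$-graded categories $\widetilde\cC(S,\bx)$ and functors $\widetilde h_*$ and $\widetilde\cC(T)$, which are invariant up to an overall shift.

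\subsection{The $q$-grading}

On the summand $f$ of $\widetilde\cB_m$, put
$$\deg_q(\alpha_i:X\cdot i\to X\cdot(i+1))=2(a_{i+1}-f_{i+1}),$$
where $a_{i+1}$ is the number of strands of $X$ on side $i+1$. The $E_s$ preserve this degree, and (B1)--(B4) are homogeneous. Hence $\widetilde\cP_m$ is $q$-graded. So is $\widetilde\cV$, and so is every module glued from these.

\begin{lemma}\label{lemma: lift}
The labeled versions of the isomorphisms of Proposition~\ref{prop: rigidity}, and of the cup and the cap, lift to $q$-graded morphisms. The relations used to prove isotopy invariance hold for the lifts, up to an overall shift.
\end{lemma}

\begin{proof}
Let $\Phi$ be one of the isomorphisms, with source a labeled polygon module. We use the notation of Section~\ref{ssec: rigidity}, and write $v_f,t_f$ for the labeled copies of $v,t$. The objects $\Phi v_f$ lift, since they are products of labeled copies of $v$. The objects $\Phi t_f$ lift, since they are iterated fibers of homogeneous maps. The basic chords and their images are homogeneous, because they are unique generators.

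The labels of the $v_f$ form a cubical lattice whose edges are given by the chords $\alpha_i$, $i\geq2$. The change in $q$-degree under $\Phi$ is a $1$-cochain on this lattice. Each square corresponds to an instance of (B3) or (B4) whose two sides are nonzero, so the cochain is a cocycle. Hence it is a coboundary, and it vanishes after we shift the lifts of the $\Phi v_f$. We shift the lifts of the $\Phi t_f$ so that the degree of $\alpha_1$ is preserved. The instances of (B3) and (B4) involving $\alpha_1$ show that the remaining basic chords keep their degrees. Thus $\Phi$ preserves $q$-degrees on $H^0\cK$, and it lifts by Lemma~\ref{lemma: truncation}. The cup lifts because $L$ does, and the cap lifts because it is the adjoint.

The commutation in Proposition~\ref{prop: moves}(1) is formal. Each of the other relations identifies two morphisms out of a polygon module; these are isomorphisms or cups. In every case the images of $v_f$ and $t_f$ are zero or have $H^0\End=\F$, nonzero basic chords have nonzero images, and Lemma~\ref{lemma: truncation}(1) applies to the image of $\cK$. Two lifts therefore differ by a shift on each $v_f$ and $t_f$, and the basic chords force these shifts to be equal. By Lemma~\ref{lemma: truncation} the lifts agree up to an overall shift.
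\end{proof}

\subsection{Proof of Theorem~\ref{thm: grading}}

Put $F=h_*\circ\cC(T)$, and let $\widetilde F$ be its labeled version. By Lemma~\ref{lemma: lift} and the proof of Theorem~\ref{thm: link}, $HH_*(\widetilde\cC(S,\bx),\widetilde F)$ is a bigraded $\Lambda$-module and an invariant of $\ell$ up to an overall shift. We claim that it equals $Kh(M,\ell)$ when the gradings are forgotten.

Fix a dissection. Consider the translations of labels which preserve $|f|$ on each face and $f_s+f_{s'}$ on each arc. Since there is only one stop, these are the $1$-cycles of the dual graph, so they form the group $H=H_1(S;\Z)$. A summand of the bar construction for $\cC(S,\bx)$ is specified by a distribution of weights over the faces and the copies of $\cU$. Its labelings form an $H$-torsor. Hence $\cC(S,\bx)$ is the orbit category of $\widetilde\cC(S,\bx)$ by $H$. In other words, its morphism spaces are graded by $H$, and $\widetilde\cC(S,\bx)$ is the associated cover.

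Without gradings, each labeled morphism is the same functor on all translates of a summand. Thus $\widetilde F$ covers $F$, and it intertwines translation by $g\in H$ with translation by $h_*g$. Consider a Hochschild chain of $(\cC(S,\bx),F)$ whose entries are homogeneous for $H$. Any lift of it to the cover fails to close up by an element of $H$, and translating the lift by $g$ changes this element by $\pm(1-h_*)g$. Since $H_1(M)=\Z$, the map $1-h_*$ is bijective. So each such chain has exactly one closed lift, and the two Hochschild complexes are isomorphic.

Finally, $Kh_w(M,\ell)$ is finitely generated over $\Lambda$ by Theorem~\ref{thm: link}(1), and $e_r$ has bidegree $(0,2r)$. Hence it is finite-dimensional in each $q$-degree. \qed

\end{document}
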